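# Fully Dynamic Minimum Cut in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We maintain a $(1+\varepsilon)$-approximate global minimum cut of a weighted graph under edge insertions and deletions in $\mathrm{poly}(\log n,1/\varepsilon)$ worst-case time per update, for polynomially bounded weights. We also maintain an exact minimum cut, whenever it has fewer than $k$ edges, in $\mathrm{poly}(k,\log n)$ time per update. The exact algorithm is deterministic with an amortized bound, or randomized with a worst-case bound. The best previous bounds were $n^{o(1)}$, even for deciding 3-edge-connectivity. Both results follow from a deterministic worst-case reduction to dynamic minimum spanning forest, which builds on the compressed path trees of Anderson, Blelloch and Tangwongsan.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph on $n\ge2$ vertices. For $\emptyset\ne S\subsetneq V$, let $\delta(S)$ be the set of edges leaving $S$. Let $\lambda(G)$ be the minimum size, or weight, of such a cut. The fully dynamic minimum cut problem is to maintain a minimum cut while edges are inserted and deleted. We write $\tilde O$ to hide factors polylogarithmic in $n$.

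### Previous results

| Guarantee | Update time | Source |
|---|---|---|
| Connectivity and 2-edge-connectivity | $\tilde O(1)$, amortized, deterministic | Holm, de Lichtenberg, Thorup [HLT01] |
| Connectivity and 2-edge-connectivity | $\tilde O(1)$, worst case, randomized | Meierhans, Probst Gutenberg, Yeh [MPY26] |
| Exact if $\lambda<k$ | $\tilde O(k^{14.5}\sqrt n)$ | Thorup [Tho07] |
| Exact if $\lambda<k$ | $\tilde O(k^{5.5}\sqrt n)$ | de Vos, Christiansen [dVC25] |
| Exact if $\lambda\le(\log n)^{o(1)}$ | $n^{o(1)}$ | Jin, Sun, Thorup [JST24] |
| Exact if $\lambda\le2^{\Theta(\log^{3/4-c}n)}$, $c>0$ | $n^{o(1)}$ | El-Hayek, Henzinger, Li [EHL26] |
| $\sqrt{2+o(1)}$-approximate, value only | $\tilde O(1)$, amortized | Thorup, Karger [TK00] |
| $(1+\varepsilon)$-approximate | $\tilde O(\sqrt n)$ | Thorup [Tho07] |
| $(1+\varepsilon)$-approximate | $n^{o(1)}$ | El-Hayek, Henzinger, Li [EHL25, EHL26] |

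For unrestricted $\lambda$, exact edge connectivity can be maintained in $\tilde O(n^{12/13})$ time [KK26]. With insertions only, polylogarithmic amortized time is possible [GHT18].

To our knowledge, no fully dynamic algorithm with polylogarithmic update time was known for $(1+\varepsilon)$-approximation, or for deciding $k$-edge-connectivity for any fixed $k\ge3$. This holds even if both amortization and randomization are allowed. We give such algorithms for both problems.

### New results

Graphs start with no edges. The parameter $k$ and the number of edges are at most $n^{O(1)}$. Randomized guarantees hold with high probability over any update sequence of polynomial length.

**Theorem 1 (exact).** For an unweighted multigraph $G$ under edge insertions and deletions, one can report after each update either that $\lambda(G)\ge k$, or the edges of a minimum cut. The update time can be made any one of the following:

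- (a) $\tilde O(k^{16})$, amortized and deterministic;
- (b) $\tilde O(k^{16})$, worst case and randomized, against an adaptive adversary;
- (c) $k^{16}n^{o(1)}$, worst case and deterministic.

The side of the cut containing a given vertex is found in $O(\log n)$ time. Initialization takes $n\cdot\mathrm{poly}(k,\log n)$ time, with an extra factor $n^{o(1)}$ in case (c).

Thus the update time is polylogarithmic for every polylogarithmic $k$, and subpolynomial for every subpolynomial $k$.

**Theorem 2 (approximate).** Let $1/n\le\varepsilon\le1$. Let $G$ be a fully dynamic simple graph with integer weights $w(e)\in[1,W]$ that fit in a machine word. Against an oblivious adversary, one can maintain a number $\tilde\lambda$ and a set $S$ with
$$\lambda(G)\le w(\delta(S))\le\tilde\lambda\le(1+\varepsilon)\lambda(G).$$
The worst-case update time is $\mathrm{poly}(\log n,1/\varepsilon)\cdot\log(2W)$. The set $S$ is accessed through membership queries, each taking $O(\log n)$ time.

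Thorup's tree-packing theorem reduces Theorem 1 to a problem about a single tree. Let $T$ be a tree on $V$. A *swap* replaces one edge of $T$ by another so that $T$ remains a tree. Each tree edge is declared *eligible* or *ineligible* when it enters $T$.

A *chord* is a pair $e=(x,y)$ of distinct vertices, ordered arbitrarily. It *covers* the edges of the tree path $T[e]=T[x,y]$. Given a multiset of chords, let $\mathrm{cov}(f)$ be the number that cover the tree edge $f$.

**Theorem 3 (least covered edge).** Let $T$ undergo swaps. Let an initially empty multiset of at most $M\le n^{O(1)}$ chords undergo insertions and deletions. There is a deterministic algorithm that, after each update, does one of the following:

- reports that every eligible edge $f$ has $\mathrm{cov}(f)\ge k$; or
- returns an eligible edge of minimum cover count, which is less than $k$, together with the chords covering it.

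In the worst case, an update makes $\tilde O(k^2)$ updates to a dynamic minimum spanning forest (MSF) structure on $\tilde O(n+kM)$ vertices, and takes $\tilde O(k^2)$ additional time.

### Approach and credit

One swap can reroute all the chords, so we cannot afford to store their paths.

Anderson, Blelloch and Tangwongsan [ABT20] process a batch of $N$ edges by expanding a cluster hierarchy of the tree from the top, only as far as the batch requires. They then run an MSF algorithm on this *compressed path tree* and discard edges by the cycle rule. They also use $k$ successive MSFs, with arrival times as weights, to certify connectivity in a sliding window. This "recent edge" idea is due to Crouch, McGregor and Stubbs [CMS13].

We make two changes.

1. We stop the expansion early, letting each cluster hold $\tilde O(k)$ chord ends. The graph on the clusters is then dense enough that most chords lie outside its $k$ successive MSFs.
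2. As the weight of a chord we use its *position along the compressed path* of a cluster.

The cycle rule then shows that each edge on the path of a discarded chord is either on a stable piece inside the chord's two clusters, or is covered by $k$ retained chords (Lemma 6). So only the stable pieces need to be recorded.

We repeat this over $O(\log n)$ levels. To stop changes from multiplying across levels, reinstated chords bypass the other levels until those are rebuilt. We take this principle from Meierhans and Probst Gutenberg [MP25]. For 2-edge-connectivity, [MPY26] also defers coverage information to later levels, using expander decompositions. Our reduction uses no expanders.

## 2. Tools

We work on a word RAM and use the following published results.

**Dynamic MSF.** The MSF of an $N$-vertex graph can be maintained under edge updates, with its changes reported, in each of these update times:

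- $O(\log^4N)$, amortized and deterministic [HLT01];
- $\mathrm{polylog}\,N$, worst case, succeeding with high probability against an adaptive adversary [MPY26];
- $N^{o(1)}$, worst case and deterministic [CGL+20].

We break weight ties by fixed edge identifiers, so the MSF is unique. Parallel edges are handled by giving the structure only the lightest edge of each parallel class. All our instances are padded to at least $n$ vertices.

**Top trees [AHLT05].** A *boundary vertex* of a subtree of $T$ is a vertex of the subtree incident to an edge of $T$ outside it. A top tree is a binary tree whose nodes are subtrees of $T$ with at most two boundary vertices. Its root is $T$, its leaves are the edges of $T$, and each non-leaf node is the edge-disjoint union of its two children.

A top tree of height $O(\log n)$ can be maintained in $O(\log n)$ worst-case time per swap, destroying and creating $O(\log n)$ nodes. During the life of a node, its edges, boundary vertices and children do not change.

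The same paper gives a *counter tree*. It stores a number on each edge of $T$ and supports the following in $O(\log n)$ worst-case time: swaps, adding a number along a path, finding a minimum edge, and finding distances and the meeting point of three vertices.

**Greedy tree packings [Tho07].** A sequence of spanning trees is a *greedy packing* if each is a minimum spanning tree when an edge is weighted by the number of earlier trees containing it. There is a constant $c_0$ with the following property. In a connected multigraph with $m$ edges and edge connectivity $\lambda$, every greedy packing of at least $c_0\lambda^7\log^3(2m)$ trees contains a tree with exactly one edge in some minimum cut.

**Cut sampling [Kar99].** Let $0<\eta\le1$. Retain each edge $e$ of an $n$-vertex multigraph independently with probability $p_e$. Suppose every cut has expected size at least $3(d+2)\eta^{-2}\ln n$. Then, with probability $1-O(n^{-d})$, every cut is within a factor $1\pm\eta$ of its expectation.

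We also use a standard construction [NI92, CMS13, ABT20]. For a weighted multigraph with edge set $B$, put
$$B_1=B,\qquad F_j=\mathrm{MSF}(B_j),\qquad B_{j+1}=B_j\setminus F_j\qquad(1\le j\le k).$$
We call $F_1,\dots,F_k$ the *$k$ forests* of $B$, and we call the edges of $B_{k+1}$ *surplus*.

**Lemma 4.**

1. The ends of a surplus edge $e$ are joined in each $F_j$ by a simple path whose edges have weight at most that of $e$.
2. An update to $B$ costs $O(k)$ MSF updates. An insertion adds at most one edge to the surplus set and removes none. A deletion removes at most one and adds none.

*Proof.* Part 1 is the cycle property of $F_j$, since $e\in B_j\setminus F_j$.

For part 2, keep each $B_j$ in an MSF structure. Inserting $e$ into $B_j$ changes $B_{j+1}$ by at most one insertion, either of $e$ or of the forest edge it displaces. Deleting $e$ from $B_j$ changes $B_{j+1}$ by at most one deletion, either of $e$ or of its replacement. Induct on $j$. ∎

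## 3. Parking most chords of a batch

### 3.1 Nodes

Maintain one top tree of $T$, modified only by swaps. For every vertex $v$, add a permanent *vertex node* $\{v\}$, which has no edges and has boundary vertex $v$. Regard $\{u\}$ and $\{v\}$ as the children of the leaf $uv$.

Vertex nodes have height 0. The height $h(a)$ of any other node is one more than the largest height of its children. Heights do not change during a node's life. Each tree edge belongs to at most one node of each height.

Fix $H=O(\log n)$ bounding both the number of possible heights and the number of nodes destroyed by a swap. Give the existing nodes distinct labels of $\beta=O(\log n)$ bits, fixed during their lives. Write $a[i]$ for bit $i$ of the label of $a$. Set
$$r=4\beta^2,\qquad\rho=16kH\beta^2,\qquad K=16\rho.$$

The *spine* of a non-root node $a$ is the tree path between its boundary vertices. It is a single vertex if there is only one boundary vertex. Fix a direction for each spine. For $x\in V(a)$, let $\hat x_a$ be the spine vertex nearest to $x$, and let $\mathrm{pos}_a(x)$ be the distance from the start of the spine to $\hat x_a$. Both can be computed in $O(\log n)$ time with a separate counter tree. Neither changes while $a$ exists.

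### 3.2 Modules

A *module* holds a set of chords, called its *members*. Chords are added and removed one at a time.

**Anchors.** When a chord is added, each of its ends $x$ is assigned a node containing $x$, called its *anchor*. A top-tree node is *full* in the module once $K$ ends have been assigned to it, counting ends that were later removed. Vertex nodes are never full.

To anchor $x$, choose any tree edge incident to $x$. Walk from the root down to that leaf and then to $\{x\}$, and take the first node that is not full.

When a swap destroys a node, all members anchored at it are removed from the module. We call this *eviction*. A swap evicts at most $HK$ members.

**Local parts.** Let $e=(x,y)$ be a member, with anchors $a\ni x$ and $b\ni y$. Call $e$ *internal* if $V(a)\subseteq V(b)$ or $V(b)\subseteq V(a)$, and *external* otherwise. An external member has neither anchor at the root. The *local part* of $e$ is the edge set
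$$P_e=\begin{cases}T[x,y]&\text{if $e$ is internal,}\\ T[x,\hat x_a]\cup T[y,\hat y_b]&\text{if $e$ is external.}\end{cases}$$
Every edge of $P_e$ lies in an anchor of $e$. Hence $P_e$ does not change while $e$ remains a member.

**Lemma 5.** If $e$ is external, its anchors are edge-disjoint. Moreover, $P_e$ consists exactly of the edges of $T[e]$ that lie in an anchor but not on that anchor's spine. In particular, $P_e\subseteq T[e]$ for every member.

*Proof.* The anchors $a,b$ are not nested, so they are edge-disjoint.

We claim that no vertex of $b$ is a non-boundary vertex of $a$. If $b$ is a vertex node, its vertex is not in $a$ at all. Otherwise, any common vertex is incident to an edge of $b$, and so is a boundary vertex of $a$.

Let $f$ be an edge of $a$ off its spine. The component $Z$ of $a-f$ that avoids the spine contains no boundary vertex of $a$. It is therefore a whole component of $T-f$, and it contains neither $y$ nor $\hat x_a$. Thus
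$$f\in T[x,y]\iff x\in Z\iff f\in T[x,\hat x_a].$$
Also, every edge of $T[x,\hat x_a]$ is an edge of $a$ off its spine. The same argument applies to $b$. ∎

**Classes.** Give an external member $(x,y)$ with anchors $(a,b)$ four weights:
$$\mathrm{pos}_a(x),\qquad-\mathrm{pos}_a(x),\qquad\mathrm{pos}_b(y),\qquad-\mathrm{pos}_b(y).$$
A *class* consists of two heights $h,h'$, two indices $i,j\in\{1,\dots,\beta\}$, two bits $\sigma,\sigma'$, and a choice of one of the four weights. The member belongs to this class if
$$h(a)=h,\qquad h(b)=h',\qquad a[i]=\sigma,\qquad b[j]=\sigma'.$$
Every external member belongs to exactly $r$ classes.

Each class defines a weighted bipartite multigraph. A member with anchors $(a,b)$ is an edge from a left copy of $a$ to a right copy of $b$, carrying the weight chosen by the class. The module maintains the $k$ forests of each class.

A member is *parked* if it is internal, or if it is surplus in all of its classes. Otherwise it is *kept*.

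**Lemma 6 (main lemma).** If $e$ is parked and $f\in T[e]\setminus P_e$, then at least $k$ kept members of the module cover $f$.

*Proof.* Since $P_e\ne T[e]$, the member $e=(x,y)$ is external. Let its anchors be $(a,b)$. At most one of them contains the edge $f$. By left-right symmetry, assume that $b$ does not. Let $Z$ be the component of $T-f$ containing $x$. Then $b$ lies entirely outside $Z$.

*Choosing the indices.* At most one node $a'$ of height $h(a)$ contains $f$. If it exists and differs from $a$, choose $i$ with $a'[i]\ne a[i]$. Otherwise choose any $i$.

Similarly, at most one node $b'$ of height $h(b)$ contains $f$, and $b'\ne b$. If it exists, choose $j$ with $b'[j]\ne b[j]$. Otherwise choose any $j$.

In the classes of $e$ with indices $i,j$, no vertex contains $f$, except possibly the left copy of $a$.

*Choosing the weight.* We choose a sign $s\in\{+1,-1\}$ such that
$$z\in V(a)\ \text{ and }\ s\cdot\mathrm{pos}_a(z)\le s\cdot\mathrm{pos}_a(x)\quad\Longrightarrow\quad z\in Z.\tag{1}$$
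If $a$ does not contain $f$, then $V(a)\subseteq Z$ and either sign works.

Otherwise, Lemma 5 puts $f$ on the spine of $a$, say between positions $q$ and $q+1$. It separates the vertices of $a$ with position at most $q$ from the other vertices of $a$. Take $s=+1$ if $\mathrm{pos}_a(x)\le q$, and $s=-1$ otherwise.

*Finding the chords.* Consider the class of $e$ with indices $i,j$ whose weight is $s$ times the position at the left anchor. The member $e$ is surplus in this class. By Lemma 4, each of its $k$ forests contains a simple path from the left copy of $a$ to the right copy of $b$, using only edges no heavier than $e$.

Fix one such path. By (1), the end at $a$ of its first chord lies in $Z$. The path is simple, so each of its later vertices is a subtree that does not contain $f$. Each such subtree lies wholly inside $Z$ or wholly outside $Z$. If no chord on the path covered $f$, induction along the path would put all these subtrees inside $Z$. This is impossible, because the last one is $b$.

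So each of the $k$ forests contains a chord covering $f$. These chords are distinct, and they are kept. ∎

**Lemma 7 (few members are kept).** Suppose that $N$ chords have been added to a module in total, and that the top tree had at most $z$ different roots at the times of these additions. Then at most $\rho z+N/4$ members are kept.

*Proof.* At most $2N/K$ nodes ever become full. When an anchor is chosen, it is either the root or a child of a full node. Each top-tree node has the same two children throughout its life. So at most $z+4N/K$ nodes are ever anchors.

A node is a left vertex in at most $8H\beta^2$ classes, since its height and label determine $h$ and $\sigma$ once $i$ is given. The same bound holds on the right. A forest has fewer edges than vertices, so all the forests together have at most
$$k\cdot16H\beta^2\,(z+4N/K)=\rho z+N/4$$
edges. Every kept member is one of them. ∎

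**Lemma 8 (few changes).** Adding or removing a member costs $O(rk)$ MSF updates. An addition puts at most $r$ chords into the parked set and takes none out. A removal takes at most $r$ chords out and puts none in.

*Proof.* This is immediate for an internal member. For an external member, apply Lemma 4 to each of its $r$ classes. ∎

## 4. Proof of Theorem 3

Let $E$ be the current multiset of chords. Put
$$L=\lceil\log_2M\rceil,\qquad\Delta=1+(L+1)HKr=O(k\log^7n).$$
We use modules at levels $0,\dots,L$. A module receives the chords left unparked by the levels above it. Modules are built in the background, so that the time bound holds in the worst case.

### 4.1 The schedule

Time $t$ is the moment when update $t$ has been processed. For each level $i$ and each integer $s\ge0$, there is a module $X_{i,s}$:

- it is *born* at time $s2^i$;
- it is *ready* from time $(s+1)2^i$ on;
- it is *current* at the times $t$ with $(s+1)2^i\le t<(s+2)2^i$;
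- it is *retired* at time $(s+4)2^i$.

A module is *alive* from its birth until its retirement. Each level also has a module $X_{i,-1}$, which is ready at time 0, follows the same schedule from then on, and never has members. At any time, each level has one current module and at most four alive modules.

For $i<L$ and $s\ge0$, the *parent* of $X_{i,s}$ is the level-$(i+1)$ module that is current at its birth. For $i<L$, the parent of $X_{i,-1}$ is $X_{i+1,-1}$. The parent of each level-$L$ module is a permanent, ready, memberless module called the *base*.

A parent is ready throughout the life of its child, and it outlives the child. To see the latter, suppose $X_{i,s}$ has parent $X_{i+1,s'}$. Then $s2^i<(s'+2)2^{i+1}$, so $(s+4)2^i<(s'+4)2^{i+1}$.

The *chain* of $X$ consists of $X$ and its ancestors. Let $D(X)$ be the set of parked members of $X$. Define the *free* chords by
$$U(\text{base})=E,\qquad U(X)=U(\mathrm{parent}(X))\setminus D(X).$$

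A module $X$ is born with no members and with a *work list* equal to $U(\mathrm{parent}(X))$. Each update is processed in three steps.

1. **Apply the update.**
   - An inserted chord joins $E$, and hence every free set. It joins no existing module or work list.
   - A deleted chord is removed from $E$, from all alive modules, and from all work lists.
   - A swap updates the top tree and causes the resulting evictions in all alive modules.
2. **Build.** Each module that is not yet ready takes $36\Delta$ chords from its work list, or all of them if fewer remain, and adds them as members.
3. **Advance the schedule.** Modules become ready, retire and are born as specified above.

A ready module receives no additions, so by Lemma 8 its parked set only shrinks. It loses at most $HKr$ chords per update. All ancestors of a ready module are ready. Therefore every ready, alive module $Y$ has the following two properties.

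**(A)** A chord leaves $U(Y)$ only when it is deleted from $E$.

**(B)** At most $\Delta$ chords enter $U(Y)$ per update.

By (A), the members of an alive module $X$ always belong to $U(\mathrm{parent}(X))$. Consequently, the parked sets along a chain are pairwise disjoint, and the kept members of $X$ belong to $U(X)$.

**Lemma 9.** A level-$i$ module $X$ has emptied its work list by the time it becomes ready. While it is ready and alive, $|U(X)|\le18\Delta2^i$.

*Proof.* Use downward induction on $i$. While $X_{i,-1}$ is alive, $|E|\le3\cdot2^i$, so the claim holds for that module.

For any other level-$i$ module, the initial work list has size $N\le36\Delta2^i$. For $i<L$ this is the induction hypothesis, and for $i=L$ it follows from $M\le2^L$. So its $2^i$ building steps empty the list.

Now let $X$ be ready and alive. At most $4\cdot2^i$ updates have occurred since its birth. Every chord of $U(X)$ is of one of three kinds.

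- It entered the parent's free set after $X$ was born. By (B), there are at most $4\Delta2^i$ such chords.
- It was evicted from $X$. There are at most $4HK2^i\le4\Delta2^i$ such chords.
- It is a kept member of $X$. By Lemma 7 with $z=2^i$, there are at most $\rho2^i+N/4\le10\Delta2^i$ such chords.

The total is at most $18\Delta2^i$. ∎

### 4.2 Recovering small cover counts

For an alive module $X$, let $q_X(f)$ be the number of chords $e$ parked on the chain of $X$ with $f\in P_e$. Here $P_e$ is taken in the unique module of the chain that parks $e$.

Now let $X$ be the current level-0 module, and define
$$c(f)=q_X(f)+|\{e\in U(X):f\in T[e]\}|.$$

**Lemma 10.** For every tree edge $f$ we have $c(f)\le\mathrm{cov}(f)$. If $c(f)<k$, then every chord covering $f$ is counted in $c(f)$, and so $c(f)=\mathrm{cov}(f)$.

*Proof.* The set $U(X)$ and the parked sets on the chain partition $E$. Since $P_e\subseteq T[e]$, the number $c(f)$ counts distinct chords that cover $f$. Call a covering chord *missed* if it is not counted. Such a chord $e$ is parked on the chain and has $f\in T[e]\setminus P_e$.

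Suppose some chord is missed. Let $Y$ be the module of lowest level on the chain that parks a missed chord. By Lemma 6, at least $k$ kept members of $Y$ cover $f$. They belong to $U(Y)$, so each is either in $U(X)$ or parked at a lower level of the chain. By the choice of $Y$, none of them is missed. Hence $c(f)\ge k$. ∎

### 4.3 Implementation and cost

**Views.** Each alive module $X$, including the base, stores a *view*. This consists of a balanced search tree holding $U(X)$ and a counter tree. The counter of a tree edge $f$ is $q_X(f)$, plus $k$ if $f$ is ineligible.

At birth, a module needs copies of its parent's view and free set. To copy them in constant time, we store the memory of each view as a binary trie indexed by address. A write copies the affected root-to-leaf path of the trie instead of overwriting it. Each memory access then takes $O(\log n)$ time, and a view is copied by copying one pointer. Unreachable trie nodes are recycled by lazy reference counting, at constant cost per allocation.

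When a chord enters or leaves $D(Y)$, we update the view of every alive module whose chain contains $Y$. There are $O(L)$ such views. Each needs one set operation and at most two path additions. Insertions into and deletions from $E$ are applied to all free sets.

For a swap, we first obtain the list of destroyed nodes. We then process the evictions in the counter trees, which still represent the old tree. Finally we apply the swap to every counter tree, giving the new edge the value 0 if it is eligible and $k$ otherwise. All remaining local parts lie in surviving nodes, so the counters stay correct.

**Forests.** The graphs $B_1,\dots,B_k$ of all classes of all modules are stored as a disjoint union in one MSF structure. A vertex is allocated when it receives its first edge and released when it becomes isolated.

A retired level-$i$ module has at most $36\Delta2^i$ members. We erase its records and MSF edges evenly over the next $2^i$ updates. Thus $O(L)$ modules occupy the MSF structure at any time, and $O(LMrk)=\tilde O(kM)$ vertices suffice.

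**Update cost.** An update causes $O(L\Delta)$ additions and removals of members, including those from building and erasing. By Lemma 8, these cost
$$O(L\Delta rk)=O(k^2\log^{10}n)$$
MSF updates. Anchoring, dictionaries and views take $\tilde O(k^2)$ further time.

**Answering.** Let $X$ be the current level-0 module. Copy its counter tree, and add 1 along $T[e]$ for each $e\in U(X)$. By Lemma 9 there are at most $18\Delta$ such chords. Each eligible edge $f$ now holds $c(f)$, and each ineligible edge holds at least $k$.

Find an edge $f$ of minimum value. If its value is at least $k$, Lemma 10 shows that every eligible edge has cover count at least $k$. Otherwise, the same lemma shows that $f$ is an eligible edge of minimum cover count.

In the latter case, every chord covering $f$ is either in $U(X)$, or is parked on the chain with an anchor containing $f$. At most $H$ nodes contain $f$, and each anchors at most $K$ members per module. This leaves $O(\Delta)$ candidates, each of which is tested with distance queries. Answering takes $\tilde O(k)$ time in total.

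This proves Theorem 3. ∎

## 5. Proof of Theorem 1

We follow the tree-packing reduction of [TK00, Tho07], and prove slightly more than Theorem 1. Let $\lambda^+(G)$ be the least size of a *nonempty* cut, or $\infty$ if $G$ has no edges. Equivalently, it is the least edge connectivity of a component with at least two vertices. We maintain a cut of size $\lambda^+(G)$ whenever $\lambda^+(G)<k$.

**Sparsification.** Maintain the $k$ forests of $G$, with all weights equal, and let $C$ be their union. By Lemma 4, if a surplus edge crosses a cut, then at least $k$ edges of $C$ cross it. Hence $G$ and $C$ have the same cuts of size less than $k$, with the same edges. An update to $G$ changes at most two edges of $C$, and $C$ has at most $k(n-1)$ edges. From now on we work with $C$ and take $M=kn$.

**The packing.** Let $p=\lceil c_0k^7\log^3(2kn)\rceil$. Fix a path of dummy edges through $V$, each of weight $p$.

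We define trees $T_1,\dots,T_p$ in order. For an edge $g$ of $C$, let $\ell_j(g)$ be the number of trees among $T_1,\dots,T_j$ that contain it. Let $T_j$ be the minimum spanning tree of $C$ together with the dummy path, where $g$ has weight $\ell_{j-1}(g)<p$. On every component of $C$, these trees restrict to a greedy packing. Each $T_j$ has its own MSF structure.

The next bound is from [TK00]. We include a proof for completeness.

**Lemma 11.** Inserting or deleting one edge of $C$ changes $\ell_j$ on at most $j$ other edges.

*Proof.* By symmetry, consider deleting an edge $e$. Use primes for the values after the deletion. We show by induction on $j$ that $\ell'_j(g)\ge\ell_j(g)$ for all $g\ne e$. This is trivial for $j=0$.

The inductive step is immediate if $\ell'_{j-1}(g)>\ell_{j-1}(g)$ or $g\notin T_j$. In the remaining case, $g\in T_j$ and its weight is unchanged, while no other weight has decreased. The ends of $g$ were not joined by lighter edges before, so they are not now. Thus $g\in T'_j$, which completes the induction.

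A deletion cannot increase the size of a maximal spanning forest of $C$. Therefore
$$\sum_{g\ne e}\bigl(\ell'_j(g)-\ell_j(g)\bigr)\le\ell_j(e)\le j.$$
The terms are nonnegative integers, so at most $j$ of them are nonzero. ∎

After an update to $C$, process $j=1,\dots,p$ in order. The changes to $\ell_j$ are computed from the changes to $\ell_{j-1}$ and to $T_j$. By Lemma 11, structure $j$ receives $O(j)$ updates, treating a weight change as a deletion followed by an insertion. The dummy path keeps its graph connected, so each update causes at most one swap. In total there are $O(p^2)$ MSF updates and swaps.

**Finding the cut.** Run Theorem 3 on each $T_j$. The chords are the edges of $C$, and the eligible tree edges are the non-dummy ones.

The chords covering an eligible edge $f$ form a cut of $C$. This cut is nonempty, because it contains $f$. Hence $\mathrm{cov}(f)\ge\lambda^+(C)$.

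Conversely, suppose $\lambda^+(C)<k$, and apply the tree-packing theorem to a component attaining this value. Some $T_j$ has exactly one edge $f$ in a minimum cut of that component. Chords of other components do not cover $f$, since their tree paths stay inside their own components. Thus $\mathrm{cov}(f)=\lambda^+(C)$ in $T_j$.

So the best of the $p$ answers is a smallest nonempty cut whenever $\lambda^+(G)<k$.

If $T_1$ has no dummy edge, then $G$ is connected and $\lambda(G)=\lambda^+(G)$. Otherwise $\lambda(G)=0$, and any dummy edge of $T_1$ defines an empty cut. In both cases the sides of the cut are the two components of a tree minus one edge. A side query therefore takes $O(\log n)$ time.

**Cost.** Each update takes $\tilde O(p^2k^2)=\tilde O(k^{16})$ MSF updates and additional time, in the worst case. Initialization creates structures of total size $n\cdot\mathrm{poly}(k,\log n)$ and inserts the dummy paths. The reduction is deterministic. Substituting the three MSF algorithms of Section 2 gives (a), (b) and (c). ∎

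## 6. Proof of Theorem 2

We use the standard sampling reduction, as in [TK00, Tho07]. For a sufficiently large constant $d$, put
$$\eta=\varepsilon/3,\qquad\kappa=\lceil3(d+2)\eta^{-2}\ln n\rceil,\qquad k=4\kappa.$$

For $j=0,\dots,\lceil\log_2(nW)\rceil$, define a multigraph $G_j$ as follows. When an edge $e$ is inserted, give it $\lfloor w(e)/2^j\rfloor$ copies. Independently, add one more copy with probability equal to the fractional part of $w(e)/2^j$. Every cut of $G_j$ then has expected size $2^{-j}$ times its weight in $G$.

Run Theorem 1(b) on each $G_j$, with multiplicities capped at $k$. Capping neither changes nor creates a cut of size less than $k$. An update to $G$ causes at most $k$ updates to each structure, which gives the claimed update time.

Let $j$ be the least index with $\lambda(G_j)<k$. Output a side $S$ of the cut found in $G_j$, together with
$$\tilde\lambda=2^j\lambda(G_j)/(1-\eta).$$

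To prove correctness, fix a time and write $\lambda=\lambda(G)$. Let $j^*$ be the largest index with $\lambda/2^{j^*}\ge\kappa$, or 0 if there is none. Since $\lambda\le nW$, we have $\lambda/2^{j^*}<2\kappa$.

The graph $G_0$ represents $G$ exactly. The adversary is oblivious, so the sampling theorem applies to $G_1,\dots,G_{j^*}$. With high probability, all their cuts are within a factor $1\pm\eta$ of their expectations.

In that event $\lambda(G_{j^*})<2(1+\eta)\kappa<k$. Hence $j$ exists and $j\le j^*$. It follows that
$$(1-\eta)\,w(\delta(S))\le2^j\lambda(G_j)\le(1+\eta)\lambda.$$
Since $(1+\eta)/(1-\eta)\le1+\varepsilon$, the claimed inequalities hold. A union bound over all times completes the proof. ∎

## 7. A consequence, and what remains open

Saranurak and Yuan [SY23] maintain the maximal $k$-edge-connected subgraphs of an $m$-edge graph under deletions in $m^{1+o(1)}$ total time, for $k=\log^{o(1)}n$. We obtain near-linear time for all polylogarithmic $k$.

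**Corollary 12.** The maximal $k$-edge-connected subgraphs of an $m$-edge graph can be computed, and maintained under edge deletions, deterministically in $(m+n)\,\mathrm{poly}(k,\log n)$ total time.

*Proof.* Insert the graph into the structure of Section 5, using version (a). Initially, and after each deletion, repeatedly delete the edges of a nonempty cut of size less than $k$ until no such cut remains.

An edge in such a cut belongs to no $k$-edge-connected subgraph. So all $k$-edge-connected subgraphs are preserved. When the process stops, every component with at least two vertices is $k$-edge-connected. The components are therefore the required subgraphs.

Each edge is inserted once and deleted at most once, which gives the time bound. ∎

Three limitations remain.

- The exponent 16 is not optimized. For $k$ above roughly $n^{1/21}$, the bound of [dVC25] is smaller.
- Theorem 2 assumes an oblivious adversary.
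- We do not obtain a polylogarithmic bound that is both deterministic and worst case. By our reduction, such a bound for dynamic MSF would give one in Theorem 1 for every polylogarithmic $k$.

## References

- **[ABT20]** D. Anderson, G. E. Blelloch, K. Tangwongsan. Work-efficient batch-incremental minimum spanning trees with applications to the sliding window model. SPAA 2020. arXiv:2002.05710.
- **[AHLT05]** S. Alstrup, J. Holm, K. de Lichtenberg, M. Thorup. Maintaining information in fully dynamic trees with top trees. *ACM Trans. Algorithms* 1(2), 2005.
- **[CGL+20]** J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.
- **[CMS13]** M. Crouch, A. McGregor, D. Stubbs. Dynamic graphs in the sliding-window model. ESA 2013.
- **[dVC25]** T. de Vos ⓡ A. B. G. Christiansen. Tree-packing revisited: faster fully dynamic min-cut and arboricity. SODA 2025. arXiv:2405.09141.
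- **[EHL25]** A. El-Hayek, M. Henzinger, J. Li. Fully dynamic approximate minimum cut in subpolynomial time per operation. SODA 2025. arXiv:2412.15069.
- **[EHL26]** A. El-Hayek, M. Henzinger, J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026. arXiv:2512.13105.
- **[GHT18]** G. Goranci, M. Henzinger, M. Thorup. Incremental exact min-cut in polylogarithmic amortized update time. *ACM Trans. Algorithms* 14(2), 2018.
- **[HLT01]** J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM* 48(4), 2001.
- **[JST24]** W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024. arXiv:2401.09700.
- **[Kar99]** D. R. Karger. Random sampling in cut, flow, and network design problems. *Math. Oper. Res.* 24(2), 1999.
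- **[KK26]** Y. Kenneth-Mordoch, R. Krauthgamer. Fully dynamic edge connectivity in $\tilde O(n^{12/13})$ time. arXiv:2607.10689.
- **[MP25]** S. Meierhans, M. Probst Gutenberg. Dynamic connectivity with expected polylogarithmic worst-case update time. arXiv:2510.08297.
- **[MPY26]** S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. FOCS 2026. arXiv:2610.00491.
- **[NI92]** H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. *Algorithmica* 7, 1992.
- **[SY23]** T. Saranurak, W. Yuan. Maximal $k$-edge-connected subgraphs in almost-linear time for small $k$. arXiv:2307.00147.
- **[Tho07]** M. Thorup. Fully-dynamic min-cut. *Combinatorica* 27(1), 2007.
- **[TK00]** M. Thorup, D. R. Karger. Dynamic graph algorithms with applications. SWAT 2000.
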